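\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\FF}{\mathbb F}
\newcommand{\CB}{\mathcal B}
\newcommand{\CK}{\mathcal K}
\newcommand{\CP}{\mathcal P}
\newcommand{\CX}{\mathcal X}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}\ }

\begin{document}
\title{A Fixed-Parameter Isomorphism Test for Graphs with\\ Excluded Topological Subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Grohe and Marx showed that isomorphism of graphs excluding $K_h$ as a topological subgraph can be decided in time $n^{f(h)}$, and asked whether the exponent can be made independent of $h$. We prove that it can: a canonical form of such a graph is computable in deterministic time $f(h)\cdot n^{O(1)}$ for a computable function $f$. In particular, \textsc{Graph Isomorphism} is fixed-parameter tractable parameterized by the maximum degree.

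The result follows from an algorithm for permutation groups. If all composition factors of a group embed in $S_d$, then strings and hypergraphs can be canonized under the group in time $f(d)$ times a polynomial of fixed degree. The algorithm reduces a problem of degree $n$ to polynomially many problems of degree $\sqrt n$ by eliminating chief factors from the bottom of the group.
\end{abstract}

\section{Introduction}

A graph $H$ is a \emph{topological subgraph} of a graph $F$ if $F$ contains a subdivision of $H$. Excluding a topological subgraph generalizes two classical restrictions that make \textsc{Graph Isomorphism} tractable: bounding the degree \cite{luks82,bl83} and excluding a minor \cite{pon91}. As the main algorithmic consequence of their structure theorem, Grohe and Marx \cite{gm15} obtained isomorphism and canonization algorithms with running time $n^{f(h)}$ for graphs excluding $K_h$ as a topological subgraph. Their paper ends by asking for time $f(h)\cdot n^{O(1)}$, and notes that this is open even for bounded degree.

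Later work has gone in two directions. The first lowers the exponent, using the methods of Babai's quasipolynomial test \cite{babai16}. Grohe, Neuen and Schweitzer \cite{gns} achieved $n^{\operatorname{polylog}d}$ for maximum degree $d$. Grohe, Neuen and Wiebking \cite{gnw} achieved $n^{\operatorname{polylog}h}$ for excluded minors, and Neuen \cite{neuen-top} did the same for excluded topological subgraphs. A recent preprint of Hajiaghayi and JafariRaviz \cite{hj} gives $n^{O(\log d)}$ for maximum degree $d$. The second direction removes the parameter from the exponent for special classes. This has been done for treewidth \cite{lpps17}, for genus (see \cite{neuen-genus}), and by Lokshtanov, Pilipczuk, Pilipczuk and Saurabh \cite{lpps22} for excluded minors, where the function $f$ is not guaranteed to be computable. The parameters maximum degree and excluded topological subgraph are left open in \cite{gns,gn,lpps22}. We settle both.

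\begin{theo}\label{th:main}
There are a computable function $f$ and a deterministic algorithm that, given $h$ and an $n$-vertex graph excluding $K_h$ as a topological subgraph, computes a canonical form of the graph in time $f(h)\cdot n^{O(1)}$.
\end{theo}

Here and throughout, $O(\cdot)$ hides only absolute constants. A graph of maximum degree $d$ has no subdivision of $K_{d+2}$, so we obtain:

\begin{cor}
Isomorphism and canonization of graphs of maximum degree $d$ can be solved in time $f(d)\cdot n^{O(1)}$ for a computable function $f$.
\end{cor}

Theorem~\ref{th:main} also yields the result of \cite{lpps22} with a computable $f$, without using the structure theory of graph minors. Almost all of the work goes into the next theorem. Let $\Gamma_d$ be the class of finite groups whose composition factors all embed in $S_d$.

\begin{theo}\label{th:groups}
Given a permutation group $G\in\Gamma_d$ on $n$ points and a set of $m$ colorings of these points, one can compute a canonical form of the set under $G$, and its stabilizer in $G$, in deterministic time $f(d)\cdot(n+m)^{O(1)}$ for a computable function $f$.
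\end{theo}

This covers string isomorphism and hypergraph isomorphism for $\Gamma_d$, as well as the intersection of cosets of two groups in $\Gamma_d$.

Luks's algorithm \cite{luks82} descends through a chain of block systems and enumerates a primitive group at every level. There can be $\Theta(\log n)$ levels, and paying a factor $f(d)$ at each of them puts $d$ into the exponent. We cut the chain in the middle instead. Our recursion has depth $\log\log n$, so it can afford a factor $f(d)$, and even a polynomial in the current degree, at every level.

The obstacle is that the group acting on the top $\sqrt n$ blocks is too large to enumerate. We avoid enumerating it in two ways. First, we never attack the whole input at once. It is enough to derive from the input \emph{some} object that the group does not fix, canonize that object, and repeat with its stabilizer. Second, we change the derived object step by step so that more and more of the kernel of the action on the blocks acts trivially on it. Each step eliminates one chief factor and solves only problems that involve at most three blocks together with the top group. Abelian chief factors lead to the problem of canonizing a vector in a module. We solve this by passing from vectors to subspaces and from subspaces to projections, for a number of rounds that depends only on $d$.

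The proof relies on earlier work as follows.
\begin{itemize}
\item We use the bound of Babai, Cameron and P\'alfy \cite{bcp} on primitive groups, Scott's lemma \cite{scott}, and standard polynomial-time algorithms for groups and modules. We do not use the local certificates of \cite{babai16} or any result of \cite{hj}.
\item Recursion on orbits and blocks is due to Luks \cite{luks82}, and canonical placement to Babai and Luks \cite{bl83}. Combining cosets computed for sub-objects, as in Section~\ref{sec:family}, is an idea found in \cite{luks99,adkt,sw}.
\item Luks and Miyazaki \cite{lm} compute stabilizers of vectors and subspaces for $\Gamma_d$ with an exponent that depends on $d$. Section~\ref{sec:tools} uses classical Clifford-theoretic arguments of the kind found there and in \cite{bcp,luks92}.
\item The passage from groups to graphs follows the strategy of \cite{gnw,neuen-top} and quotes one combinatorial theorem from each. The canonical form is assembled bottom-up, as in \cite{gm15}.
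\end{itemize}

Sections~\ref{sec:prelim} and~\ref{sec:canon} fix the terminology. Section~\ref{sec:global} states the Double Coset Theorem and deduces it from four lemmas. Section~\ref{sec:tools} provides two structural tools, and Section~\ref{sec:proofs} proves the four lemmas. Theorem~\ref{th:groups} is proved in Section~\ref{sec:hyper} and Theorem~\ref{th:main} in Section~\ref{sec:graphs}.

\section{Preliminaries}\label{sec:prelim}

Groups act on the right, and logarithms are binary. We write $G_x$ for a stabilizer and $G^J$ for the permutation group that $G$ induces on $J$. We assume $d\ge2$. The class $\Gamma_d$ is closed under subgroups, quotients and extensions \cite{luks82}. All groups given to our algorithms are permutation groups in $\Gamma_d$, specified by generators. The letter $f$ denotes a computable function that may change from line to line. \emph{Fpt time} means $f(d)$ times a polynomial of absolute degree in the input size. We often use the inequality $(\log x)^a\le f(a)\cdot x$ for $x\ge2$.

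\begin{fact}[\cite{bcp,ls}]\label{f:bcp}
There is a computable $c_0=c_0(d)$ such that every primitive group in $\Gamma_d$ of degree $m$ has order at most $m^{c_0}$.
\end{fact}

\begin{cor}\label{c:chief}
There is a computable $c_1=c_1(d)$ such that $|G:C_G(X)|\le|X|^{c_1}$ for every chief factor $X$ of a group $G\in\Gamma_d$.
\end{cor}

\begin{proof}
If $X$ is abelian, then $X\rtimes G/C_G(X)$ is primitive on $X$. Otherwise $X=T^k$ with $|T|\le d!$, and $G/C_G(X)$ embeds in $\operatorname{Aut}(T)\wr Q$ with $Q\in\Gamma_d$ of degree $k$. Induction along orbits and blocks, using $m\le2^{m-1}$, gives $|Q|\le2^{c_0(k-1)}$. As $|X|\ge2^k$, the bound follows.
\end{proof}

\begin{fact}[Scott \cite{scott}]\label{f:scott}
Let $S$ be a subgroup of a direct product $\prod_{v\in I}T_v$ of nonabelian simple groups that projects onto every factor. Then $I$ has a partition into \emph{strips} such that $S$ is the direct product of one full diagonal subgroup for each strip. In particular, $S$ determines an isomorphism $T_v\to T_{v'}$ whenever $v,v'$ lie in the same strip.
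\end{fact}

A $G$-set is \emph{explicit} if its elements are listed, together with the permutations induced by the generators of $G$. Modules and affine spaces are over $\FF_p$ with $p\le d$, and are given by one matrix for each generator.

\begin{fact}\label{f:alg}
The following can be computed in deterministic time polynomial in the input size and $d$.
\begin{enumerate}[label=(\arabic*),nosep]
\item Orders, membership, orbits, block systems, point stabilizers, and lexicographically least elements of cosets. Values of homomorphisms given on generators. Kernels and preimages for actions on explicit sets. If $H$ normalizes $N$, the group $H\cap N$ and factorizations of elements of $HN$ \cite{seress}.
\item A chief series through given normal subgroups, decompositions of its factors into simple groups, and Sylow subgroups \cite{kantor,kl,ronyai}.
\item A composition series of a module, and the homogeneous components of a semisimple module \cite{ronyai}.
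\item Presentations and constructive membership for solvable matrix groups whose orders have no prime divisor larger than $d$ \cite{luks92}.
\end{enumerate}
\end{fact}

Consequently, the kernel of a linear or affine action of $G$ can be computed within the same bound. It is generated by its intersections with one Sylow subgroup of $G$ for each prime, and (4) gives these intersections.

\section{Canonization under a Group}\label{sec:canon}

Let $x$ be an element of a $G$-set, not necessarily an explicit one. Data computed from $x$ are \emph{orbit-invariant} if they depend only on $G$, the $G$-set, and the orbit $xG$. To \emph{canonize $x$ under $G$} is to compute $g\in G$ such that $x^*=xg$ is orbit-invariant, together with generators of $G_{x^*}$. The \emph{placement} of $x$ is the right coset
\[
\operatorname{pl}(x)=\{g\in G\mid x^*g=x\}
\]
of $G_{x^*}$. It satisfies $\operatorname{pl}(xg)=\operatorname{pl}(x)g$.

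We represent a subgroup by the lexicographically least coset representatives along the pointwise stabilizer chain of the ordered domain. We represent a coset by its subgroup and its least element. These encodings are unique and have polynomial size. All auxiliary choices, such as chief series, bases, and names of elements, are made by fixed deterministic rules from orbit-invariant data. They are therefore orbit-invariant too.

An object $y=y(x)$ is \emph{derived} from $x$ if it lies in an orbit-invariant $G$-set and $y(xg)=y(x)g$ for all $g\in G$. It is \emph{equivalent} to $x$ if moreover $G_y=G_x$. In that case, canonizing $y$ canonizes $x$. We say that $x$ is \emph{moved} if $G_x\ne G$. This is tested on the generators, and an object that is not moved is already canonical.

\begin{lem}
The following rules are valid, with polynomial overhead for each call.
\begin{enumerate}[label=(R\arabic*),nosep]
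\item If $y$ is derived from $x$, we may canonize $y$, apply the same group element to $x$, and continue under $G_{y^*}$. Hence it suffices to be able to derive and canonize a moved object from every moved $x$. This takes at most $\log|G|$ rounds.
\item Canonization under $G$ reduces to $m$ canonizations under a subgroup of index $m$. An object whose orbit has size $m$ can be canonized by listing the orbit. A pair $(j,y)$, with $j$ in an explicit $G$-set, can be canonized by one call under a point stabilizer.
\item If $L\trianglelefteq G$ is transitive on $xG$, canonization under $G$ reduces to canonization under $L$.
\item If $R\trianglelefteq G$ acts trivially, we may replace $G$ by any faithful permutation representation of $G/R$.
\end{enumerate}
\end{lem}

\begin{proof}
In (R1), two inputs from the same $G$-orbit are carried into the same $G_{y^*}$-orbit, and each round at least halves the group. For (R2), write $G=\bigcup_t tH$, canonize every $xt$ under $H$, and take the least result. The calls attaining this result give coset representatives of $H_{x^*}$ in $G_{x^*}$. Stabilizers for listed orbits come from Schreier generators, and a pair is handled by moving $j$ to the least point of its orbit. For (R3), the canonical form $x^*$ under $L$ is orbit-invariant for $G$. For each generator $g$ of $G$, canonizing $x^*g$ under $L$ gives $l_g\in L$ with $x^*gl_g=x^*$. The elements $gl_g$ and $L_{x^*}$ generate $G_{x^*}$. For (R4), take preimages.
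\end{proof}

We work with three kinds of objects.

\step{Strings.} A string is a function from an explicit $G$-set, its \emph{domain}, to $\mathbb N$. We regard subsets of the domain as strings.

\step{Families.} A family $z$ over an explicit set $J$ assigns to each $j\in J$ an integer label and a right coset $z_j$ of a subgroup of $G$. Cosets with the same label must be cosets of the same subgroup. The action is $(zg)_{jg}=z_jg$, and the labels are carried along. A string is a family in which every coset equals $G$.

Families arise by \emph{bundling}. Let $y=(y_j)_{j\in J}$ be a collection of objects with action $(yg)_{jg}=y_jg$, and suppose that we can canonize the $y_j$ under the stabilizers $G_j$. By (R2) we can canonize the pairs $(j,y_j)$ under $G$. Put $z_j=\operatorname{pl}(j,y_j)$, and label $j$ by the rank of $(j,y_j)^*$ among the canonical forms that occur. The list of these forms is orbit-invariant, and the form and the placement determine the pair. So $z$ is equivalent to $y$.

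\step{Affine points.} Let $G$ act on an affine space $U$ with translation module $W$. We call $U$ \emph{irreducible} if $W$ is. Suppose that $u\in U$ is moved. Take a composition series $W=W_0>W_1>\cdots$, and let $i$ be least such that the image of $u$ in $U/W_i$ is moved. Its image in $U/W_{i-1}$ is fixed, hence orbit-invariant. The fiber of $U/W_i$ over that point is an irreducible affine space containing a moved point derived from $u$. We call it the \emph{leading section}. We also note a special case of (R3).
\begin{enumerate}[label=(R5)]
\item If a normal subgroup $L$ acts on $U$ by translations and is transitive on $uG$, then $u$ can be canonized in polynomial time.
\end{enumerate}
Indeed, linear algebra finds the least point of $uL$ and an element of $L$ that reaches it. Its stabilizer in $L$ is the kernel of $L$ on $U$.

\section{The Double Coset Theorem}\label{sec:global}

For a permutation group $P$, let $\DC(P)$ be the following problem: given $G\le P\times P$ and $w\in P$, canonize $w$ under the action $w\cdot(a,b)=a^{-1}wb$ of $G$.

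Taking $G=H\times A$ canonizes a coset $Hw$ under a subgroup $A$ of $P$. An algorithm for $\DC(P)$ also serves for all subgroups of $P$. By (R1) and (R4), $\DC(P_1\times\dots\times P_k)$ reduces to one instance of each $\DC(P_i)$.

\begin{theo}[Double Coset Theorem]\label{th:dc}
For $P\in\Gamma_d$ of degree $n$, the problem $\DC(P)$ can be solved in time $f(d)\cdot n^{O(1)}$.
\end{theo}

The proof uses four lemmas. The first deals with primitive groups.

\begin{lem}[Primitive Lemma]\label{l:prim}
If $P\in\Gamma_d$ is primitive, then $\DC(P)$ can be solved in fpt time.
\end{lem}

The next two say that large objects cost only a polynomial factor more than double cosets. They are needed because the top group of degree $\sqrt n$ will have to act on objects of size $n^{O(1)}$. The oracle queries have size polynomial in the degree of $G$, however large the object is.

\begin{lem}[Family Lemma]\label{l:family}
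With an oracle for $\DC(G)$, families can be canonized under any subgroup of $G$ in fpt time.
\end{lem}

\begin{lem}[Linear Lemma]\label{l:linear}
With an oracle for $\DC(G)$, affine points can be canonized under any subgroup of $G$ in fpt time.
\end{lem}

The last lemma cuts a group along a block system. Its proof uses the previous two.

\begin{lem}[Extension Lemma]\label{l:ext}
Let $P\in\Gamma_d$ be transitive with a block system $\CB$. Then $\DC(P)$ can be solved in fpt time with oracles for $\DC(P^{\CB})$ and for $\DC((P_B)^B)$, $B\in\CB$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{th:dc}]
A permutation group embeds in the product of its transitive constituents, so we may assume that $P$ is transitive. Let $T(n)$ be the worst-case time for transitive groups of degree at most $n$, and let $n\ge2$.

Take a maximal chain of block systems, including the trivial ones. It has consecutive members $\CB'$ and $\CB$ whose blocks have size at most $\sqrt n$ and more than $\sqrt n$, respectively. Apply Lemma~\ref{l:ext} to $P$ and $\CB'$, and then to $P^{\CB'}$ and the block system induced by $\CB$. An application is omitted if its block system is trivial. The remaining queries concern groups of degree at most $\sqrt n$, and primitive groups of degree at most $n$. Lemma~\ref{l:prim} answers the latter. Hence
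\[
T(n)\le f(d)\,n^{C}\bigl(T(\lfloor\sqrt n\rfloor)+1\bigr)
\]
for an absolute constant $C$. This recursion has depth at most $1+\log\log n$, and the exponents $C,C/2,C/4,\dots$ sum to at most $2C$. Thus $T(n)=O\bigl((2f(d))^{1+\log\log n}n^{2C}\bigr)$. The first factor is at most $f'(d)\cdot n$ for a computable $f'$.
\end{proof}

\section{Imprimitivity and Small Chief Factors}\label{sec:tools}

\begin{lem}\label{l:imprim}
There is a computable integer $c=c(d)\ge\max\{c_0,c_1,2\}$ with the following property. Given $G\in\Gamma_d$ and an irreducible $G$-module $W$, one can compute in fpt time a decomposition $W=\bigoplus_{j\in J}W_j$ whose summands are permuted transitively by $G$, such that $G_j$ is irreducible on $W_j$ and induces on it a group of order at most $(2\dim W_j)^c$.
\end{lem}

\begin{proof}
Let $M=\dim W$. Since we can compute the kernel, we work modulo it and regard $G$ as a subgroup of $\mathrm{GL}(W)$.

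We construct pairwise commuting normal subgroups $X_1,X_2,\dots$ with product $S$, starting from $S=1$. While $C_G(S)\not\le S$, choose $X_i\le C_G(S)$ such that $X_i/Z(S)$ is a chief factor of $G$, and replace $S$ by $SX_i$. The group $C_G(S)$ is computable, being the kernel of the conjugation action on the linear span of $S$. At the end, $C_G(S)=Z(S)=:Z$. Each $\bar X_i=X_i/Z(X_i)$ is trivial or a chief factor of $G$, and $S/Z\cong\prod_i\bar X_i$.

By Clifford's theorem, $G$ permutes the homogeneous components of the $S$-module $W$ transitively, and the stabilizer of a component is irreducible on it. If there are several components, we decompose one of them recursively under its stabilizer and take the $G$-translates of the summands. It remains to show that $|G|\le(2M)^c$ if $W$ is homogeneous.

In that case an irreducible $S$-submodule is faithful, so $Z$ embeds in $\FF_{p^e}^\times$ for some $e\le M$. By the lifting-the-exponent formula, a power of a prime $\ell\le d$ that divides $p^e-1$ is at most $p^de$. Hence $Z$ is cyclic of order at most $(d^dM)^d$.

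An irreducible $S$-constituent over the algebraic closure is also faithful, since these constituents are Galois conjugate. It is a tensor product of faithful irreducible $X_i$-modules, of dimensions $w_i$ with $\prod_iw_i\le M$. If $\bar X_i$ is abelian, coset representatives of $Z(X_i)$ are eigenvectors for conjugation by $X_i$, with pairwise distinct characters. They are therefore linearly independent matrices, and $|\bar X_i|\le w_i^2$. If $\bar X_i=T^k$ is nonabelian, then $X_i$ is a central product of its center and $k$ quasisimple groups. So $w_i\ge2^k$ and $|\bar X_i|\le w_i^{\log d!}$. Altogether $|S/Z|\le M^{\max\{2,\log d!\}}$.

By Corollary~\ref{c:chief}, the subgroup $D$ centralizing $Z$ and all $\bar X_i$ has index at most $|Z|\,|S/Z|^{c_1}$. The group $D/C_G(S)$ embeds in $\operatorname{Hom}(S/Z,Z)$, which has order at most $|S/Z|$ because $Z$ is cyclic. Therefore $|G|\le|Z|^2|S/Z|^{c_1+1}\le(2M)^c$ for a suitable $c$.
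\end{proof}

We fix this $c$ from now on. Call a group \emph{$b$-fine} if all its chief factors have order at most $b$. Equivalently, it has a normal series with factors of order at most $b$. The property passes to subgroups and quotients.

\begin{lem}\label{l:fine}
Given $K\trianglelefteq G\in\Gamma_d$ with $|G/K|\le\gamma$, where $\gamma\ge2$, and an integer $k\ge1$, one can compute in fpt time a subgroup $K\le H\trianglelefteq G$ of index at most $f(d,k)\gamma^{1/k}$ such that $H/K$ is $\max\{d,\gamma^{1/k}\}$-fine.
\end{lem}

\begin{proof}
A chief series of $G/K$ has at most $k$ factors $X$ of order greater than $\gamma^{1/k}$. Write each of them as a direct product $\prod_{j\in J}X_j$, using its simple factors if it is nonabelian and Lemma~\ref{l:imprim} otherwise. Then $G$ is transitive on $J$, we have $|J|\le\log\gamma$, and $G_j$ induces at most $f(d)(\log\gamma)^c$ automorphisms of $X_j$.

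If $|J|<k$, let $H_X=C_G(X)$. Its index is at most $k!\,(f(d)(\log\gamma)^c)^k$. The part of $X$ covered by a subgroup of $H_X$ is central in that subgroup, so it splits into factors of prime order at most $d$.

If $|J|\ge k$, take a maximal chain of block systems on $J$. Let $H_X$ be the kernel on the coarsest member with at least $k$ blocks. The next coarser member has fewer than $k$ blocks, so Fact~\ref{f:bcp} bounds the index of $H_X$ by $k!\,(\log\gamma)^{ck}$. Now $X$ is a direct product of at least $k$ subgroups of equal order, all normalized by $H_X$. Each has order at most $\gamma^{1/k}$.

Let $H$ be the intersection of the groups $H_X$. Intersecting the refined series with $H$ shows that $H/K$ is as fine as claimed. The index of $H$ is at most $f(d,k)(\log\gamma)^{ck^2}$, which is at most $f'(d,k)\gamma^{1/k}$.
\end{proof}

\section{Proofs of the Four Lemmas}\label{sec:proofs}

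\subsection{Primitive groups}

\begin{proof}[Proof of Lemma~\ref{l:prim}]
Let $P$ have degree $n$, so $|P|\le n^c$. Lemma~\ref{l:fine} with $k=c$ gives a $\max\{d,n\}$-fine subgroup $H\trianglelefteq P$ of index at most $f(d)n$. By (R2) we may assume that $G\le H\times H$. Let $H=H_0>H_1>\dots>H_r=1$ be a chief series of $H$. For each $i$, the group $G$ acts on the left cosets of $H_i$ in $P$, and it fixes $wH_0$. We canonize $wH_1,\dots,wH_r$ in turn by (R1). Once $wH_i$ is fixed, the orbit of $wH_{i+1}$ has size at most $|H_i:H_{i+1}|\le\max\{d,n\}$ and can be listed.
\end{proof}

\subsection{Families}\label{sec:family}

\begin{proof}[Proof of Lemma~\ref{l:family}]
Let $A\le G$ be the acting group and let $z$ be a family over $J$, with $m=|J|$. If $m=1$, one oracle call suffices. Otherwise there are three cases.
\begin{enumerate}[label=(\arabic*)]
\item \emph{$A$ is intransitive on $J$.} Canonize the restrictions of $z$ to the orbits one after another, by (R1).
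\item \emph{$A$ is transitive and has a nontrivial block system $\CB$.} Canonize the restrictions to the blocks recursively. Bundle them into a family over $\CB$, and canonize that family recursively.
\item \emph{$A^J$ is primitive.} Then $|A^J|\le m^c$. Lemma~\ref{l:fine} with $k=c^2$ gives $H\le A$ of index at most $f(d)m$ such that $H^J$ is $b$-fine, where $b=\max\{d,m^{1/c}\}$. Pass to $H$ by (R2) and run a \emph{modified recursion}. It treats cases (1) and (2) as above. In the primitive case it passes to the kernel of the action by (R2) and then applies (1).
\end{enumerate}
Every primitive group met in the modified recursion is a section of $H^J$. A minimal normal subgroup of it is transitive, so its degree is at most $b$. Its order is therefore at most $\rho=d^cm$.

We count the leaves of the recursion. For $q\ge2$, a bound of the form $a\cdot(\text{size of the index set})^q$ is preserved by case (1). It is also preserved by case (2), because $m_1m_2^q+m_1^q\le(m_1m_2)^q$ for $m_1,m_2\ge2$. Hence the modified recursion has at most $\rho m^2$ leaves, and case (3) has at most $f(d)m^4$. The same bound then holds for the whole recursion. Each node takes fpt time.
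\end{proof}

\subsection{Affine spaces}

We first isolate the central step. It trades a moved point for a moved vector in a slightly larger space, on which a substantial part of the group acts trivially.

\begin{lem}\label{l:round}
Let $G\in\Gamma_d$ act on an irreducible affine space $U$ of dimension $m>b$. Suppose that $K\trianglelefteq G$ acts trivially and that $G/K$ is $b$-fine of order at most $\gamma$. From a moved point $u\in U$ one can derive, in time $f(d)$ times a polynomial in the input size and $b^c$, either
\begin{enumerate}[label=(\roman*),nosep]
\item a moved subspace whose orbit has size at most $b^c$, or
\item a moved vector in a module of dimension at most $b^{c+1}m\log\gamma$, on which an orbit-invariant subgroup $K\le L\trianglelefteq G$ with $|L/K|\ge m/b$ acts trivially.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ be the translation module, and take a chief series $K=L_0<L_1<\dots<L_r=G$. Put
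\[
X_i=\operatorname{span}\{ug-u\mid g\in L_i\}.
\]
The identity $ugg'-u=(ug-u)g'+(ug'-u)$ shows that $X_i$ is an $L_i$-submodule. It also shows that $X_i$ is generated, as such, by the vectors $ug-u$ with $g$ in any generating set of $L_i$ modulo $K$. As $L_i$ is normal, $X_i$ is derived from $u$.

We have $X_0=0$ and $X_r=W$. Let $s$ be least with $X_{s+1}=W$. Then $|L_{s+1}/K|\ge m$, so $|L_s/K|\ge m/b$. Moreover $X_s\ne0$, for otherwise the orbit $uL_{s+1}$ would have at most $b<m$ points.

As an $L_{s+1}$-module, $W$ has at most $\log\gamma$ generators. As an $L_s$-module it therefore has at most $b\log\gamma$. An endomorphism is determined by its values on generators, so
\begin{equation}\label{eq:end}
\dim\End_{L_t}(W)\le bm\log\gamma\qquad\text{for all }t\ge s.
\end{equation}

We proceed in stages $t=s,s+1,\dots$. Stage $t$ starts with a derived $L_t$-submodule $Y$ different from $0$ and $W$. Initially $Y=X_s$. Irreducibility forces $t<r$, so the process must end. Let
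\[
\Xi=L_{t+1}/L_t,\qquad H=C_G(\Xi),\qquad \Delta=G/H.
\]
Then $L_t\le H\trianglelefteq G$, and $|\Delta|\le b^c$ by Corollary~\ref{c:chief}. Compute the largest $H$-submodule contained in $Y$, by repeatedly intersecting with translates under the generators of $H$. If it is nonzero, it is moved and we have outcome (i). So assume that $Y$ contains no nonzero $H$-submodule. Since $H$ is normal, neither does any $G$-translate of $Y$.

The group $G$ acts on $\Pi=\Delta\times\Xi$ by $(C,\xi)g=(Cg,\xi^g)$, and $H$ acts trivially. Fix a linear order on $\Pi$. For $C=Hg\in\Delta$, let $<_C$ be the image of this order under $g$.

A \emph{state} is a derived collection $(Y_C)_{C\in\Delta}$ of $L_t$-submodules, each contained in a $G$-translate of $Y$. We require that they are not all zero and that the nonzero ones have equal dimension. The first state has $Y_C=Y$ for all $C$. For $\pi=(C,\xi)\in\Pi$ put $Y_\pi=Y_C\xi$. This is well defined because $Y_C$ is an $L_t$-submodule. The collection $(Y_\pi)$ is derived, since $Y_Cg\xi^g=Y_C\xi g$.

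For each $C\in\Delta$, \emph{scan} the spaces $Y_\pi$ in the order $<_C$, maintaining a sum $S$ that is initially zero:
\begin{itemize}[nosep]
\item if $Y_\pi\le S$, skip $Y_\pi$;
\item otherwise, if $Y_\pi\cap S=0$, add $Y_\pi$ to $S$;
\item otherwise, stop and return $Y_\pi\cap S$.
\end{itemize}
The scan at $Cg$ for the input $ug$ is the $g$-image of the scan at $C$ for $u$. If some scans stop, we form a new state. It has the returned space at each $C$ where this space has the least dimension among those returned, and zero elsewhere. The common dimension has decreased.

After at most $m$ repetitions, no scan stops. Every scan then expresses the same space $S=\sum_\pi Y_\pi$ as an ordered direct sum of some of the $Y_\pi$. This $S$ is a derived nonzero $L_{t+1}$-submodule. If $S\ne W$, we begin stage $t+1$ with $Y=S$.

If $S=W$, let $e_C$ be the projection onto the first summand of the scan at $C$, along the other summands. Then $e=(e_C)_{C\in\Delta}$ is a derived vector in $\End_{L_t}(W)^\Delta$, with the action $(eg)_{Cg}=g^{-1}e_Cg$. The group $L=L_t$ acts trivially on this module, and \eqref{eq:end} bounds its dimension as required. If $H$ fixed $e$, the image of $e_C$ would be a nonzero $H$-submodule inside a translate of $Y$, which we have excluded. So $e$ is moved, and we have outcome (ii).
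\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:linear}]
We write $G$ for the acting group; the oracle covers all its subgroups. By (R1) and passage to leading sections, it suffices to canonize a point $u$ of an irreducible space $U$.

\step{Reduction to small groups.} Decompose the translation module as in Lemma~\ref{l:imprim}, and let $U_j=U/\bigoplus_{j'\ne j}W_{j'}$. The point $u$ is equivalent to the collection of its images $u_j\in U_j$. By bundling and Lemma~\ref{l:family}, it suffices to canonize the $u_j$ under the groups $G_j$.

The kernel of $G_j$ on $W_j$ acts on $U_j$ by translations, which form a $G_j$-submodule of $W_j$. If this submodule is nonzero, it is all of $W_j$ and (R5) applies. Otherwise $G_j$ induces on $U_j$ a group of order at most $(2\dim U_j)^c$.

\step{Small groups.} We may now assume that $\dim U=M$, and that the kernel $K$ of $G$ on $U$ has index at most $\gamma=\mu^c$, where $\mu=2M$. Put $b=\mu^{1/(4c^3)}$. If $b<d$, then $\gamma\le f(d)$ and we list the orbit. Otherwise, Lemma~\ref{l:fine} with $k=4c^4$ and rule (R2) let us assume that $G/K$ is $b$-fine, at the cost of a factor $f(d)\mu$.

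Keep $\mu$, $\gamma$ and $b$ fixed. We describe a recursive procedure. Its input is a point in an affine $G$-space, together with a normal subgroup $K$ that acts trivially and for which $G/K$ is $b$-fine of order at most $\gamma$. While the point is moved, the procedure takes the leading section, of dimension $m$ say, and does the following.
\begin{itemize}
\item If $m\le\mu^{1/c}$, it canonizes the point of the leading section by the reduction to small groups. The groups arising there have order at most $2^c\mu$, so their orbits can be listed.
\item If $m>\mu^{1/c}$, it applies Lemma~\ref{l:round}. In outcome (i) it lists the orbit, which has size at most $b^c\le\mu$. In outcome (ii) it canonizes the new vector recursively, with $L$ in place of $K$.
\end{itemize}
It then passes to the stabilizer by (R1). The stabilizer contains $K$, so the assumptions persist.

Each descent in the recursion divides $|G/K|$ by at least $\mu^{1/c}/b\ge\mu^{1/(2c)}$. The depth is therefore at most $2c^2$. Each invocation makes at most $\log\gamma$ recursive calls, so there are at most $(1+\log\gamma)^{2c^2}\le f(d)\mu$ invocations. Since $2c^2(c+1)\le4c^3$, every dimension encountered is at most
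\[
M\bigl(b^{c+1}\log\gamma\bigr)^{2c^2}\le M\mu(\log\gamma)^{2c^2}\le f(d)\mu^3 .
\]
Thus the procedure runs in fpt time.
\end{proof}

\subsection{Extensions}

Let $P\le\operatorname{Sym}(\Omega)$ and $\CB$ be as in Lemma~\ref{l:ext}, and let $n=|\Omega|$. The group $G\le P\times P$ acts faithfully on the disjoint union of two copies $\Omega_1,\Omega_2$ of $\Omega$. We identify $w$ with its graph, a subset of $\Omega_1\times\Omega_2$.

Let $\CB_*$ be the set of blocks in the two copies, and let $N$ be the kernel of $G$ on $\CB_*$. For $B\in\CB_*$, let $R_B\trianglelefteq N$ consist of the elements of $N$ that fix $B$ pointwise. For a triple $\bar B=(B_1,B_2,B_3)$ of blocks, not necessarily distinct, let $R_{\bar B}=R_{B_1}\cap R_{B_2}\cap R_{B_3}$.

\begin{lem}\label{l:central}
If $A\le N$, then each chief factor of $A$ is centralized by $A\cap R_B$ for some $B\in\CB_*$.
\end{lem}

\begin{proof}
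Enumerate the blocks as $B_1,B_2,\dots$, and put $A_i=A\cap R_{B_1}\cap\dots\cap R_{B_i}$. This is a normal series from $A_0=A$ to $1$, and $[A_{i-1},A\cap R_{B_i}]\le A_i$. By the Jordan--H\"older theorem, each chief factor of $A$ is $A$-isomorphic to a factor in a refinement of this series.
\end{proof}

Call a family \emph{admissible} if its index set has at most $8n^3$ elements and is fixed pointwise by $N$. Call an explicit $G$-set \emph{local} if each of its points is fixed by some $R_{\bar B}$.

\begin{lem}\label{l:tools}
With the oracles of Lemma~\ref{l:ext}, the following can be done in fpt time.
\begin{enumerate}[label=(E\arabic*),nosep]
\item Canonize a string or an affine point under a group $A\le G_{\bar B}$, provided that $A\cap R_{\bar B}$ acts trivially on the domain or the affine space.
\item Canonize under $G$ an admissible family that is fixed by $N$.
\item Canonize an admissible family under any subgroup of $N$.
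\item Convert a string on a local set into an equivalent admissible family.
\end{enumerate}
\end{lem}

\begin{proof}
The groups $G_{\bar B}/R_{\bar B}$, $G/N$ and $N$ embed in direct products of copies of $P^{\CB}$ and of groups $(P_B)^B$. So the oracles solve $\DC$ for all of them. Now (E1) and (E2) follow from (R4) and Lemmas~\ref{l:family} and~\ref{l:linear}.

For (E3), by (R1) it suffices to canonize one coset $Hg$ under $A\le N$. The least element $g_0$ of $HNg$ is orbit-invariant for $A$. The coset $Hg$ is determined by $H$ and by $Hg\cap Ng_0=(H\cap N)xg_0$, where $x\in N$. So it suffices to canonize $(H\cap N)x$ under $g_0Ag_0^{-1}\le N$. This is an instance of $\DC(N)$.

For (E4), restrict the string to the set of fixed points of $R_{\bar B}$, for each $\bar B\in\CB_*^3$. These sets cover the domain. Canonize the restrictions by (E1) and bundle them.
\end{proof}

Fix a series $N=L_0>L_1>\dots>L_r=1$ whose factors are chief factors of $G$. For a family $z$, let $z^{[i]}$ be the derived family with the same labels and with cosets $z_jL_i$. The next lemma eliminates one factor of the series.

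\begin{lem}[Layer Lemma]\label{l:layer}
Let $z$ be a moved admissible family that is fixed by $L_{s+1}$, and suppose that $z^{[s]}$ is fixed by $G$. With the oracles, one can derive in fpt time a moved admissible family $z'$ such that either $L_s$ fixes $z'$, or $L_s$ is transitive on $z'G$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:ext}]
By (R1), it suffices to derive and canonize a moved object whenever $w$ is moved. The groups $N$, $R_B$ and $L_i$ are recomputed in each round. The set $\Omega_1\times\Omega_2$ is local, so (E4) gives a moved admissible family $z$.

If $z^{[0]}$ is moved, we canonize it by (E2). Otherwise let $s$ be largest such that $z^{[s]}$ is fixed by $G$. Then $s<r$, and we apply Lemma~\ref{l:layer} to $z^{[s+1]}$. If $L_s$ is transitive on $z'G$, we canonize $z'$ by (E3) and (R3). If $L_s$ fixes $z'$, we repeat this paragraph with $z'$ in place of $z$. Since $(z')^{[i]}=z'$ is moved for all $i\ge s$, the value of $s$ decreases. So there are at most $r\le\log|G|$ repetitions. Admissibility keeps the sizes of the families from growing.
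\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:layer}]
Let $J$ be the index set and $V=L_s/L_{s+1}$. Let $\Lambda_j$ be the orbit of the coset $z_j$ under $L_s$. It consists of the cosets of the same subgroup that lie inside $z_jL_s$. Since $z^{[s]}$, with its labels, is fixed by $G$, the sets $\Lambda_j$ are orbit-invariant and satisfy $\Lambda_jg=\Lambda_{jg}$. The group $V$ acts transitively on each $\Lambda_j$. As $z$ is moved, some $\Lambda_j$ has more than one element.

The sets $\Lambda_j$ may be exponentially large, and we do not list them. The coset containing the least element of $z_jL_s$ is an orbit-invariant base point of $\Lambda_j$. By Fact~\ref{f:alg}(1), we can compute stabilizers in $V$ and find an element of $V$ taking the base point to any given point.

\step{The abelian case.} Suppose that $V$ is elementary abelian. Then $\prod_j\Lambda_j$ is an affine $G$-space of dimension at most $|J|\log|G|$, on which $V$ acts by translations. As an $N$-module, its translation module is a direct sum of quotients of $V$. The family $z$ is a moved point of this space. Let $u\in U$ be the resulting moved point of the leading section, and let $W$ be the translation module of $U$.

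For $B\in\CB_*$, put $W_B=[W,R_B]$. An irreducible quotient of the $N$-module $W$ is $N$-isomorphic to a chief factor of $N$. By Lemma~\ref{l:central}, some $R_B$ centralizes it, and then $W_B\ne W$. The intersection of all the $W_B$ is thus a proper $G$-submodule, so it is zero. Hence $u$ is equivalent to the collection of its images $u_B\in U/W_B$.

The group $R_B\trianglelefteq G_B$ acts on $U/W_B$ by translations. To canonize $u_B$ under $G_B$, first canonize its image modulo these translations by (E1). After that, $R_B$ is transitive on the remaining orbit and (R5) applies. Bundling gives an admissible family $z'$ equivalent to $u$. The translations that $L_s$ induces on $U$ form a $G$-submodule of $W$. So $L_s$ acts on $U$ either trivially or transitively, and $z'$ is as required.

\step{The nonabelian case.} Now let $V=\prod_{v\in I}T_v$, where the $T_v$ are simple of order at most $d!$. Put $C_v=C_N(T_v)$ and $V^v=\prod_{v'\ne v}T_{v'}$. For each $N$-orbit $O$ on $I$, the group $\prod_{v\in O}T_v$ is a chief factor of $N$. By Lemma~\ref{l:central} there is a block $B$ with $R_B\le C_v$ for all $v\in O$. We then call $(B,O)$ an \emph{anchor}. The anchors form an explicit $G$-set of size at most $2n\log|G|\le8n^3$, and $N$ fixes all of them.

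\step{Claim.} \emph{Suppose that $I$ has an orbit-invariant partition into parts $\CK$ that are unions of $N$-orbits and are permuted by $G$. Let $y=(y_\CK)$ be a derived moved collection of strings, on whose domains $L_{s+1}$ acts trivially. Suppose that $T_v$ acts trivially on the domain of $y_\CK$ whenever $v\notin\CK$. If, for every anchor $(B,O)$, we can canonize $y_\CK$ for the part $\CK\supseteq O$ under $G_{B,O}$, then we can derive a family as in the lemma.}

\smallskip
Bundle these strings into an admissible family $\tilde z$ over the anchors. It is equivalent to $y$. If $\tilde z^{[s]}$ is moved, we output it, as it is fixed by $L_s$. Otherwise, for every $g\in G$ and every anchor, the canonical forms obtained from $y$ and $yg$ agree and the placements differ by an element of $L_s$. Thus $(yg)_\CK\in y_\CK V$ for every part $\CK$. The groups $\prod_{v\in\CK}T_v$ act independently on the different parts, so $yg\in yV$. Hence $L_s$ is transitive on $\tilde zG$, and we output $\tilde z$. This proves the claim.

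\medskip
We distinguish three cases. They use the sets $\Lambda_j/C_v$ and $\Delta_{j,v}=\Lambda_j/V^v$ of orbits on $\Lambda_j$. The group $T_v$ is transitive on both, so each has at most $d!$ elements. We name an element by the least element of $T_v$ that reaches it from the base point. Equality in $\Delta_{j,v}$ is tested using the stabilizer of the base point in $V$. Equality in $\Lambda_j/C_v$ is tested by membership in the product of $C_v$ with the stabilizer of $v$ and the base point in $N$. In this way the disjoint unions over all $(j,v)$ become explicit orbit-invariant $G$-sets.

\step{Case 1: some $C_v$ is intransitive on some $\Lambda_j$.} Let $y$ select, for every $(j,v)$, the image of $z_j$ in $\Lambda_j/C_v$. Then $y$ is moved by $V$. Take the $N$-orbits on $I$ as the parts. If $(B,O)$ is an anchor, then $R_B$ acts trivially on $\Lambda_j/C_v$ for all $j\in J$ and $v\in O$. So (E1) canonizes $y_O$, and the claim applies.

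\medskip
From now on, every $C_v$ is transitive on every $\Lambda_j$. Then $T_v$ and $C_v$ act on $\Delta_{j,v}$ as commuting transitive groups. As $T_v$ is simple, it acts either regularly or trivially.

\step{Case 2: some $T_v$ acts regularly on some $\Delta_{j,v}$.} Consider only the pairs $(j,v)$ with a regular action. Let $y$ select the image $\delta_{j,v}\in\Delta_{j,v}$ of $z_j$ for each such pair. For any two such pairs $(j,v),(j',v)$, let $y'$ select the $T_v$-orbit of $(\delta_{j,v},\delta_{j',v})$ in $(\Delta_{j,v}\times\Delta_{j',v})/T_v$. The string $y$ is moved by $V$, and $L_s$ acts trivially on the domain of $y'$. By regularity, $y'$ determines the $V$-orbit of $y$.

We show that both domains are local. Let $C^0$ be the kernel of $C_v$ on $\Delta_{j,v}$. The group $C_v/C^0$ is transitive and centralizes a regular group, so it is the full centralizer and is isomorphic to $T_v$. It is therefore a chief factor of the stabilizer $N_v$. By Lemma~\ref{l:central}, it is centralized by $N_v\cap R_{B'}$ for some $B'$. Choose $B$ with $R_B\le C_v$. Since $C_v/C^0$ has trivial center, $R_B\cap R_{B'}\le C^0$. So two blocks suffice for $\Delta_{j,v}$, and three suffice for $\Delta_{j,v}\times\Delta_{j',v}$.

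If $y'$ is moved, convert it by (E4) and output the result, which is fixed by $L_s$. Otherwise $yG=yV$. In that case, convert $y$ by (E4) and output the result.

\step{Case 3: every $\Delta_{j,v}$ is a single point.} Then the stabilizer $S_j$ of $z_j$ in $V$ projects onto every $T_v$, and Fact~\ref{f:scott} applies to it. Introduce an \emph{edge} $e=(j,v,v')$ for any two distinct $v,v'$ in a common strip of $S_j$. Let $\varphi_e\colon T_v\to T_{v'}$ be the isomorphism determined by $S_j$.

Changing $z_j$ within $\Lambda_j$ conjugates $S_j$ in $V$. This preserves the strips and changes each $\varphi_e$ by an inner automorphism. So the edges form an orbit-invariant explicit $G$-set, and $\varphi=(\varphi_e)$ is a derived string that selects, for each edge, one isomorphism from an orbit-invariant class modulo inner automorphisms. There is at least one edge, since some $S_j$ is a proper subgroup of $V$. If $v$ is an end of $e$, then $T_v$ moves $\varphi_e$.

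Suppose first that some edge has both ends in the same $N$-orbit. Keep only the edges of this kind, and take the $N$-orbits as the parts. For an anchor $(B,O)$, the group $R_B$ acts trivially on the data inside $O$. So (E1) and the claim apply.

Otherwise, every strip meets every $N$-orbit at most once. Take as parts the connected components of the graph on $I$ formed by the edges, after also joining any two elements of the same $N$-orbit. By the claim, it remains to canonize the restriction of $\varphi$ to a part $\CK$ under $G_{B,O}$, where $(B,O)$ is an anchor with $O\subseteq\CK$.

Let $I_0=O$, and let $I_{k+1}$ consist of $I_k$ and its neighbors along edges. These sets are $G_{B,O}$-invariant and exhaust $\CK$. If $x\in R_B$ fixes $v$ and $(j,v,v')$ is an edge, then $v'x$ lies in the same strip of $S_j$ and in the same $N$-orbit as $v'$. Hence $v'x=v'$. By induction, $R_B$ fixes every vertex and every edge of $\CK$.

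We apply (R1) for $k=0,1,\dots$. The current group $A\le G_{B,O}$ is kept subject to three conditions:
\begin{enumerate}[label=(\alph*),nosep]
\item the isomorphisms on edges inside $I_k$ have been canonized and are fixed by $A$;
\item $A\cap R_B$ centralizes $T_v$ for all $v\in I_k$;
\item $A$ contains the preimage in $L_s$ of $T_v$ for all $v\in I\setminus I_k$.
\end{enumerate}
They hold for $k=0$ and $A=G_{B,O}$, since there are no edges inside $O$. Put $I'=I_{k+1}\setminus I_k$. We advance in three steps.

First, for any two edges $e=(j,a,v)$ and $e'=(j',a',v)$ with $a,a'\in I_k$ and $v\in I'$, form the isomorphism $T_a\to T_{a'}$ given by $\varphi_e$ followed by $\varphi_{e'}^{-1}$. These isomorphisms form a string. By (b), $A\cap R_B$ acts trivially on its domain, so we can canonize it by (E1). Condition (c) persists, because $T_v$ acts trivially on this domain for $v\notin I_k$.

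Second, consider the isomorphisms on the edges from $I_k$ to $I'$. Any two assignments in their current $A$-orbit have the same compositions as in the first step. At each $v\in I'$ they therefore differ by a single inner automorphism of $T_v$, common to all incoming edges. So the preimage of $\prod_{v\in I'}T_v$, which is a normal subgroup of $A$ by (c), is transitive on this orbit. We canonize under that subgroup by trying the elements of each $T_v$ separately, and then apply (R3). In the resulting stabilizer, an element of $R_B$ fixes each incoming isomorphism and centralizes its source. It therefore centralizes its target as well. This gives (b) for $I_{k+1}$.

Third, canonize the isomorphisms on the edges inside $I'$ by (E1). Now (a) holds for $I_{k+1}$. So does (c), since the groups $T_v$ with $v\notin I_{k+1}$ act trivially in all three steps.

When $I_k=\CK$, the restriction of $\varphi$ has been canonized. This completes Case 3.

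\medskip
In every case, the explicit sets have size $f(d)n^{O(1)}$, and we make $n^{O(1)}$ calls to Lemma~\ref{l:tools}. The time bound follows.
\end{proof}

This completes the proof of Theorem~\ref{th:dc}. The oracles in Lemmas~\ref{l:family} and~\ref{l:linear} can now be dropped: strings, families and affine points can be canonized in fpt time under every group in $\Gamma_d$.

\section{Hypergraphs}\label{sec:hyper}

\begin{proof}[Proof of Theorem~\ref{th:groups}]
More generally, let $J$ and $Y$ be explicit $G$-sets, and let $\CX$ be a set of at most $m$ functions $J\to Y$, with the action $(xg)(jg)=x(j)g$. For $J'\subseteq J$, let $\CX|J'$ be the set of restrictions to $J'$. It also has at most $m$ elements.

We use the recursion of Section~\ref{sec:family}. If $|J|=1$, then $\CX$ is a subset of $Y$, which is a string. Case (3) only passes to subgroups, so it is unchanged. Cases (1) and (2) are adapted as follows.

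In case (1), let $J_1,\dots,J_k$ be the orbits, and put $J_{\le i}=J_1\cup\dots\cup J_i$. Suppose that $\CX|J_{\le i-1}$ has been canonized. Canonize $\CX|J_i$ recursively under the current stabilizer. Now $(\CX|J_{\le i-1})\times(\CX|J_i)$ is an explicit set for the new stabilizer, of size at most $m^2$. The set $\CX|J_{\le i}$ is a subset of it, and we canonize it as a string.

In case (2), canonize the sets $\CX|B$ for $B\in\CB$ recursively, bundle them, and canonize the resulting family. For the stabilizer, $Y'=\bigsqcup_{B\in\CB}\CX|B$ is then an explicit set of size at most $m|J|$. The set $\CX$ is equivalent to the set of functions $B\mapsto x|B$ from $\CB$ to $Y'$, where $x\in\CX$. We canonize this set recursively.

The count in Section~\ref{sec:family} still gives at most $f(d)|J|^4$ leaves, and each node takes fpt time.
\end{proof}

\section{Canonization of Graphs}\label{sec:graphs}

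Let $\chi$ be a coloring of the ordered pairs of a finite set, in which diagonal and off-diagonal pairs have different colors. A graph $F$ is viewed as the coloring that records equality and adjacency. A partition is \emph{equitable} if, for any two classes $Q$ and $Q'$, the multiset
\[
\chi(v,Q')=\{\!\{(\chi(v,w),\chi(w,v))\mid w\in Q'\}\!\}
\]
is the same for all $v\in Q$. Call a partition \emph{$(t,X)$-stable} if it is equitable, every element of $X$ forms a singleton class, and no class has size between $2$ and $t$.

There is a coarsest such partition. To find it, start with the singletons of $X$ and one class for the rest. Then alternate two operations until nothing changes: refine according to the multisets $\chi(v,Q')$, and split every class of size at most $t$ into singletons. By induction, every $(t,X)$-stable partition refines each partition in this sequence. The \emph{closure} $\cl_t(\chi,X)$ is the union of the singleton classes of the final partition. We quote two results about it.

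\begin{fact}[Grohe, Neuen and Wiebking {\cite[Theorem 4.1]{gnw}}]\label{f:gnw}
Let $F$ exclude $K_h$ as a topological subgraph, let $X\subseteq V(F)$, and let $t\ge3h^3$. Then every connected component of $F-\cl_t(F,X)$ has fewer than $h$ neighbors.
\end{fact}

\begin{fact}[Neuen {\cite[Theorem 1.2]{neuen-top}}]\label{f:neuen}
There is an absolute constant $a$ with the following property. Let $F$ be connected and exclude $K_h$ as a topological subgraph, and let $t\ge ah^5$. Let $\chi(v,w)$ be the color of $(v,w,w)$ computed by the $3$-dimensional Weisfeiler--Leman algorithm on $F$. Then some color class $X\ne\emptyset$ of the coloring $v\mapsto\chi(v,v)$ satisfies $X\subseteq\cl_t(\chi,\{v\})$ for all $v\in X$.
\end{fact}

The coloring $\chi$ can be computed in polynomial time, with isomorphism-invariant names for the colors. Choosing the least suitable color makes $X$ isomorphism-invariant as well.

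A \emph{labeling} of a set $\CP$ is a bijection $\CP\to\{1,\dots,|\CP|\}$. The next lemma is a canonization version of the use of closures in \cite{neuen-hyp,gnw}.

\begin{lem}\label{l:labels}
Let $t\ge2$. Given a pair coloring $\chi$ of $n$ points and a tuple $\bar x$ enumerating a set $X$, one can compute in time $f(t)n^{O(1)}$ the coarsest $(t,X)$-stable partition $\CP$ and a coset $\lambda G$ of labelings of $\CP$, where $G\le S_{|\CP|}$ lies in $\Gamma_t$. Isomorphic inputs $(\chi,\bar x)$ give the same group $G$, and every isomorphism carries one coset to the other.
\end{lem}

\begin{proof}
We maintain such a coset throughout the construction of $\CP$. Initially the classes are ordered by $\bar x$, with the remaining class last, and $G=1$.

In a refinement step, a new class $Q$ defines a function on the old classes. Its value at $Q'$ records whether $Q\subseteq Q'$, and the multiset $\chi(v,Q')$ for $v\in Q$. Distinct new classes define distinct functions. Transport this set of functions by $\lambda$, and canonize it under $G$ by Theorem~\ref{th:groups}. The old labelings that produce the canonical form make up a coset of its stabilizer. Each of them labels the new classes by the lexicographic order of their functions. The resulting labelings form a coset of a homomorphic image of the stabilizer.

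In a splitting step, first canonize the string of class sizes. Then replace each small class, at its position in the labeling, by its elements in every possible order. The new group is an extension of a product of symmetric groups of degree at most $t$ by a subgroup of $G$.

Both steps preserve membership in $\Gamma_t$ and commute with isomorphisms. There are $O(n)$ steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $F$ be the input graph, and let $t$ be the least integer with $t\ge\max\{3h^3,ah^5\}$. A \emph{piece} is a nonempty connected vertex set $Z$ whose neighborhood $S$ has fewer than $h$ elements. The components of $F$ are pieces.

For a piece $Z$, let $\chi$ and $X$ be given by Fact~\ref{f:neuen} for $F[Z]$, and put
\[
D=\cl_t(F[Z\cup S],X\cup S).
\]
The \emph{children} of $Z$ are the components of $F[Z\cup S]-D$. All their neighbors in $F$ lie in $D$, and they are pieces by Fact~\ref{f:gnw}. Starting from the components of $F$, we obtain a forest of pieces. It has at most $n$ nodes, since the nonempty sets $D\setminus S$ are pairwise disjoint.

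Working upwards, we compute for every piece $Z$ in the forest and every enumeration $\bar s$ of $S$ a linear order on $Z\cup S$ that begins with $\bar s$. The resulting labeled copy of $F[Z\cup S]$, denoted $\operatorname{code}(Z,\bar s)$, will depend only on the isomorphism type of $(F[Z\cup S],\bar s)$. There are at most $h!\,n$ such subproblems.

Fix $Z$, $\bar s$ and $v\in X$. Color the pairs of $Z\cup S$ by equality and adjacency, and within $Z$ also by $\chi$. Apply Lemma~\ref{l:labels} to this coloring and the tuple $\bar sv$, obtaining $\CP$ and $\lambda G$. The restriction of $\CP$ to $Z$ is $(t,\{v\})$-stable for $\chi$. By Fact~\ref{f:neuen}, all elements of $X$ are singletons of $\CP$. Hence $\CP$ is $(t,X\cup S)$-stable for $F[Z\cup S]$, and all elements of $D$ are singletons of $\CP$.

Form the set consisting of the following colored tuples over $D$, using different colors for the four kinds:
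\begin{itemize}[nosep]
\item the vertices of $D$;
\item the edges of $F[D]$, in both orientations;
\item the tuple $\bar s$, if it is nonempty;
\item every tuple $\bar s'$ that enumerates the neighborhood of a child. Its color records the multiset of the graphs $\operatorname{code}(Z',\bar s')$, over all children $Z'$ with that neighborhood.
\end{itemize}
A colored tuple can be encoded as a coloring of $\CP$ that gives the color and position of each entry and is zero elsewhere. There are $O(n^2+h!\,n)$ tuples. Transport this set by $\lambda$, and canonize it under $G$ by Theorem~\ref{th:groups}.

Order $D$ by any labeling that attains the canonical form, and move $\bar s$ to the front. For each child $Z'$, let $\bar s'$ be the increasing enumeration of its neighborhood. Sort the children by the positions of $\bar s'$ and then by $\operatorname{code}(Z',\bar s')$, breaking ties arbitrarily. Append the vertices of each child in the order computed for $(Z',\bar s')$.

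The labeled graph obtained in this way is determined by the canonical form of the set of colored tuples. By induction and Lemma~\ref{l:labels}, it depends only on the isomorphism type of $(F[Z\cup S],\bar s,v)$. Let $\operatorname{code}(Z,\bar s)$ be the least of these graphs over all $v\in X$, and keep the corresponding order.

Finally, sort the components of $F$ by their codes and concatenate their orders. This gives a canonical form of $F$. We have made $h!\,n^{O(1)}$ calls to Theorem~\ref{th:groups}, each with $d=t$ and on an input of size $h!\,n^{O(1)}$.
\end{proof}

\section{Conclusions}

We have shown that isomorphism and canonization are fixed-parameter tractable when parameterized by the size of an excluded topological subgraph, which answers the question of Grohe and Marx. The algorithm behind this result works for every permutation group in $\Gamma_d$. Any isomorphism test that reduces in fpt time to string or hypergraph isomorphism for such groups thereby becomes a fixed-parameter algorithm.

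We have not tried to optimize the exponent, and our function $f$ grows very fast. The main source is the absorption of powers of $\log n$, with exponents depending on $d$, into $f(d)\cdot n$. When the parameter grows quickly with $n$, the bounds of \cite{neuen-top,hj} remain better than ours, and we obtain nothing new for general graphs. A polynomial $f$ would put \textsc{Graph Isomorphism} in polynomial time. A natural intermediate question is whether time $2^{\operatorname{polylog}h}\cdot n^{O(1)}$ is possible, which would contain both Theorem~\ref{th:main} and Babai's theorem.

\end{document}
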